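# Spheres, filaments and sheets: solutions of the Liouville equation that are bounded from above

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of $-\Delta u=e^{2u}$ in $\mathbb R^3$ that is bounded from above is symmetric, and strictly decreasing, about a point, a line or a plane. No assumption is made on mass, decay, periodicity or stability. In every dimension, such a solution either decreases at most logarithmically or is symmetric about a hyperplane. We also prove the sharp area growth estimate conjectured by Cai, Lai and Zhang.

## 1. Introduction

We study
$$-\Delta u=e^{2u}\ \text{ in }\mathbb R^n,\qquad \sup u<\infty .\tag{1.1}$$
These are the solutions obtained by blowing up at a maximum point. For $n=2$ they describe conformal metrics of curvature one. For $n=3$, (1.1) is Emden's equation for an isothermal self-gravitating gas of bounded density.

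**Known results.** In the plane, Chen and Li [CL] classified the solutions of finite mass. Eremenko, Gui, Li and Xu [EGLX] classified all solutions of (1.1): they are radial or belong to an explicit family with a line of symmetry. Cai, Lai and Zhang [CLZ] gave a second proof. They showed that $\int_{B_R}e^{2u}=O(R^{2-\epsilon})$, even for pinched variable curvature, and conjectured that $\epsilon=1$. Both proofs use the holomorphic function $u_{zz}-u_z^2$.

For $n\ge3$ the known results need further hypotheses.

- Concave solutions are one-dimensional ([EGLX]; in full generality, Gui, Li, Wang and Xu [GLWX]).
- No solution has finite Morse index when $3\le n\le9$ [DF].
- For $n=3$, the asymptotics are known when $|x|^2e^{2u}$ is bounded [BV].
- There is a small-energy regularity and blow-up theory [D, DH, FWWW].

To my knowledge, no symmetry theorem for general solutions of (1.1) was known in any dimension $n\geq3$.

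**Theorem 1.** *Let $u$ solve (1.1) in $\mathbb R^3$. There is a point, a line or a plane $\Sigma$ such that $u$ is invariant under every isometry fixing $\Sigma$ pointwise, and strictly decreases along every ray leaving $\Sigma$ orthogonally. With $M(R)=\int_{B_R}e^{2u}$ and a universal $\delta_0>0$, exactly one of the following holds.*

- *Sphere: $\Sigma$ is a point and $M(R)/R\to4\pi$.*
- *Filament: $\Sigma$ is a line and $4\pi(1+\delta_0)\le\liminf M(R)/R\le\limsup M(R)/R<\infty$.*
- *Sheet: $\Sigma$ is a plane and $M(R)/R^2$ has a positive finite limit.*

**Theorem 2.** *Let $u$ solve (1.1) with $n\ge3$. Either $u\ge-C\log(2+|x|)$, or $u$ is symmetric and strictly decreasing about a hyperplane $\Sigma$, and $u=-\theta\operatorname{dist}(x,\Sigma)+o(|x|)$ for some $\theta>0$.*

**Theorem 3.** *Let $n\ge2$, let $0\le K\le\Lambda$ be measurable, and let $u\le M$ solve $-\Delta u=Ke^{2u}$ in $\mathbb R^n$. Then*
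$$|\nabla u|\le C_n\sqrt\Lambda\, e^M,\qquad \int_{B_R}Ke^{2u}\le C_n\sqrt\Lambda\, e^MR^{n-1}.$$

Theorem 3 contains the conjecture of [CLZ]. The solution $\log\operatorname{sech}x_1$ shows that the exponent is sharp.

All three cases of Theorem 1 occur: take the radial solution, and the planar solutions of [CL] and [EGLX] extended trivially. The last examples show that sheets need not be one-dimensional. We do not classify the profiles within the filament and sheet classes. The upper bound on $u$ cannot be dropped, as $x_1+\log\operatorname{sech}(e^{x_1}\cos x_2)$ shows.

**Method.** Sections 3–5 identify the blow-downs. The scaled Dirichlet energy of a filament diverges, so we develop a blow-up analysis under mass bounds alone. It yields a lower bound on line density that excludes junctions at infinity.

Sections 6–7 prove symmetry. They use the fact that the midpoints of the chords of the superlevel sets satisfy an exact linear nonlocal equation with a positive kernel. This is an infinitesimal form of continuous Steiner symmetrization [B, CHVY]; midpoints of chords are also used in [GHPY].

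The iteration is in the spirit of the neck improvement of [BC]. Section 2 is in the spirit of [BCN], Lemma 3.2 follows the method of [NTTV], and the use of convex test functions recalls [AA].

**Notation.** $N$ is the fundamental solution of $-\Delta$, $\rho=e^{2u}$, and $\rho(Z)=\int_Z\rho$. We pass to subsequences freely. After Section 2, $K$ denotes a constant.

## 2. Proof of Theorem 3

After a dilation, $v=M-u$ satisfies $v\ge0$ and $0\le\Delta v\le e^{-2v}$. Harnack's inequality and the interior gradient estimate give
$$\sup_{B_{s/2}}|\nabla v|\le C\Big(v(0)/s+s\sup_{B_s}\Delta v\Big).\tag{2.1}$$
So it suffices to bound $|\nabla v(0)|$ when $a=v(0)$ is large. Fix a large dimensional constant $k$ and put $\epsilon=k^{-n}/8$. Let $r\le\epsilon a$ be maximal such that $v\ge a/2$ on $B_r$.

Define $\phi$ by $\phi(0)=0$ and $\phi'(v)=\exp(\frac12e^{-2v}-\frac12)$. Then $v/2\le\phi(v)\le v$, and $\phi(v)$ is superharmonic where $|\nabla v|>1$. On $B_{kr}\setminus B_r$, the function
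$$\psi=\tfrac a4\big((|x|/r)^{1-n}-k^{1-n}\big)$$
is strictly subharmonic and has $|\nabla\psi|\ge2$. Hence $\phi(v)-\psi$ has no interior minimum. It is nonnegative on the boundary, so $v\ge c_ka$ on $B_{kr/2}$.

By (2.1), $|v-a|\le Ca/k+Ckr^2e^{-2c_ka}<a/2$ on $\overline B_r$. Therefore $r=\epsilon a$, and (2.1) with $s=r$ gives $|\nabla v(0)|\le C$. The mass bound follows from the divergence theorem. ∎

## 3. Logarithmic or linear growth

From now on $n\ge3$ and, after scaling, $u\le0$. The tensor
$$T=\nabla u\otimes\nabla u-\tfrac12(|\nabla u|^2-e^{2u})\,\mathrm{Id}$$
is divergence free. Put $v=1-u\ge1$. Fix a centre $x$, write $\langle\cdot\rangle$ for the mean over $\partial B_r(x)$, and use dots for derivatives in $t=\log r$. Set $Y=\langle v^2\rangle^{1/2}$ and
$$(\mu,\ D,\ G)=\frac{r^{2-n}}{|\mathbb S^{n-1}|}\int_{B_r(x)}\big(\rho,\ |\nabla u|^2-\rho,\ (1+v)\rho\big).$$
Green's and Pohozaev's identities give
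$$\langle v_t\rangle=\mu,\qquad Y\dot Y=D+G,\qquad \dot D=2\langle v_t^2\rangle-2\mu .\tag{3.1}$$
Splitting the integral at $v=2t+1$ shows that $G\le C(1+(1+t)\mu)$ for $t\ge0$.

**Lemma 3.1.** *Let $V$ be a nonconstant locally uniform limit of $V_j=v(x_j+r_j\,\cdot)/M_j$, where $r_j\to\infty$ and $M_j/\log r_j\to\infty$. Suppose that for some $\gamma\in(0,1]$ we have $V=O(|x|^\gamma)$ at infinity and $V\in C^\alpha_{\rm loc}$ for all $\alpha<\gamma$. Then $\gamma=1$, and $V$ is a multiple of the distance to a hyperplane.*

*Proof.* We have $\Delta V_j=r_j^2M_j^{-1}e^{2-2M_jV_j}$, so $V$ is harmonic where it is positive, and $V\Delta V=0$. The identity $\Delta V_j^2=2|\nabla V_j|^2+2V_j\Delta V_j$ then gives strong convergence in $H^1_{\rm loc}$. Consequently $\nabla V\otimes\nabla V-\frac12|\nabla V|^2\mathrm{Id}$ is divergence free. By Almgren's computation, the frequency of $V$ about any point is nondecreasing, and is constant only if $V$ is homogeneous about that point.

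The set $Z=\{V=0\}$ is nonempty by Liouville's theorem. At each point of $Z$, the frequency is at least $\gamma$ at radius $0$ and at most $\gamma$ at infinity. So $V$ is $\gamma$-homogeneous about every point of $Z$. Thus $Z$ is an affine subspace, and $V$ is invariant along it.

A subspace of codimension at least two would be removable, so $Z$ is a hyperplane. Then $V$ is linear on each side, and the divergence-free tensor forces equal slopes. ∎

**Lemma 3.2.** *For $0<\alpha<1$, $R\ge1$ and every $x$,*
$$[v]_{C^\alpha(B_R(x))}\le C\Big(1+R^{-\alpha}\sup_{B_{2R}(x)}v\Big).$$

*Proof.* Suppose this fails with $C=j$ on some ball. Maximize $d^\alpha|v(p)-v(q)|/|p-q|^\alpha$, where $d$ is the distance from $\{p,q\}$ to $\partial B_{2R}(x)$. At the maximum put $x_j=p$, $r_j=|p-q|$ and $M_j=|v(p)-v(q)|$. Then $d/r_j\to\infty$ and $M_j/r_j^\alpha\to\infty$. Theorem 3 gives $r_j\to\infty$.

The functions $V_j-V_j(0)$ converge to a nonconstant function with global $C^\alpha$ seminorm at most one. If $V_j(0)\to\infty$, this limit is harmonic, which is impossible. Otherwise it contradicts Lemma 3.1. ∎

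**Proposition 3.3.** *One of the following holds.*

**(L)** *$v\le C\log(2+|x|)$, and $D\le2Y$ for all centres and radii.*

**(P)** *With centre $0$, we have $Y(R)=R^{1+o(1)}$ and $Y(KR)/Y(R)\to K$, and $Y(R)/R$ has a finite limit. The functions $v(R\,\cdot)/Y(R)$ are bounded in $C^{1/2}_{\rm loc}$, and all their limits have the form $\sqrt n\,|x\cdot e|$ with $|e|=1$.*

*Proof.* Let $\mathcal N=(D-2Y)/Y^2$. Where $\mathcal N>0$ we have $\dot Y\ge D/Y>2$. Since $\langle v_t^2\rangle^{1/2}\ge\max(\mu,\dot Y)$, we get $\dot D\ge2\dot Y(\dot Y-1)$ there. Hence
$$Y^2\dot{\mathcal N}\ge2\dot Y(\dot Y-D/Y)\ge0 .$$

If $\mathcal N\le0$ at all radii, integrating $Y\dot Y\le2Y+G$ gives $Y^2\le C(1+t)Y$. Since $v$ is subharmonic, $v\le C\log(2+|x|)$.

Otherwise $\mathcal N$ increases to a limit $\gamma>0$. We have
$$\dot Y/Y=\mathcal N+2/Y+G/Y^2,\tag{3.2}$$
so $Y\ge cr^c$. In particular, the alternative does not depend on the centre. The last two terms of (3.2) are integrable in $t$, because $t\le C\sqrt Y$ and $\mu Y^{-3/2}\le\langle v\rangle^{-3/2}\frac d{dt}\langle v\rangle$. Therefore $Y(R)=R^{\gamma+o(1)}$, $Y(KR)/Y(R)\to K^\gamma$, and $Y(R)/R^\gamma$ has a finite limit. Theorem 3 gives $\gamma\le1$.

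By Lemma 3.2, the blow-downs are bounded in $C^\alpha_{\rm loc}$ for all $\alpha<\gamma$. Their limits have quadratic mean $K^\gamma$ on $\partial B_K$. Lemma 3.1 finishes the proof. ∎

## 4. Blow-up under mass bounds in $\mathbb R^3$

In this section $n=3$, and all solutions of (1.1) are assumed to satisfy
$$\int\frac{\rho}{1+|y|^2}<\infty,\qquad\nabla u=\nabla N*\rho.\tag{4.1}$$
We do not normalize $\sup u$ here. Define
$$\mu^*(x,r)=\int_1^\infty\mu(x,sr)\frac{ds}{s^2},\qquad h(x,r)=-\log r-\langle u\rangle,\qquad E=\tfrac12D-h.$$
These quantities are invariant under the rescaling $u\mapsto u(x+r\,\cdot)+\log r$. From (3.1) we get the standard formulas
$$\dot h=\mu-1,\qquad\dot E=\langle(u_t+1)^2\rangle .\tag{4.2}$$

If $\mu^*(0,1)\le K$ and $l\ge1$, then (4.1) gives
$$\big|u+h(0,1)-N*(\rho1_{B_{2l}})\big|\le C(K,l)\quad\text{on }B_l.\tag{4.3}$$
In particular, $u\ge-h(0,1)-C$ on $B_l$, and $h(0,1)\ge-C$. Bounded changes of $x$ and $\log r$ change $h$ by a bounded amount.

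Let $B$ be a bounded Lipschitz domain and $X$ a vector field. Multiplying $\nabla\rho=2\rho\nabla u$ by $X$ gives the virial identity
$$\begin{aligned}\iint_{B\times B}\frac{(X(x)-X(y))\cdot(x-y)}{4\pi|x-y|^3}\rho\rho={}&\int_B\rho\operatorname{div}X-\int_{\partial B}\rho\,X\cdot \mathbf n\\&-\iint_{B\times B^c}\frac{X(x)\cdot(x-y)}{2\pi|x-y|^3}\rho\rho .\end{aligned}\tag{4.4}$$
Here $\rho\rho$ stands for $\rho(x)\rho(y)\,dx\,dy$. The integrand on the left is nonnegative when $X$ is the gradient of a convex function.

Call a sequence of solutions *tame* if $\mu_j^*(0,1)$ is bounded. Write $h_j=h_j(0,1)$. After passing to a subsequence:

- $\rho_j\rightharpoonup\nu$, and $u_j+h_j$ converges in $L^1_{\rm loc}$;
- $h_j$ is bounded or tends to $+\infty$;
- there is a closed set $S$ off which $u_j$ is locally bounded above, and each point of $S$ is a limit of points $x_j$ with $u_j(x_j)\to\infty$.

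Off $S$, the functions $u_j+h_j$ converge in $C^2_{\rm loc}$. In particular, if $h_j\to\infty$, then $\nu$ is supported on $S$.

**Lemma 4.1.** *If $\mu^*(p,r)\le K$ and $e^{-u(p)}\le r/8$, then*
$$h(p,r)\le C_K+\frac Cr\iint_{B_r(p)^2}\frac{\rho\rho}{|x-y|}.$$

*Proof.* Take $r=1$ and start at $q=p$. Whenever possible, move a distance at most $e^{-u(q)}$ to a point where $u>u(q)+1$. The process stops at some $q\in B_{1/4}(p)$ such that $u\le u(q)+1$ on $B_\tau(q)$, where $\tau=e^{-u(q)}\le1/8$.

Then $E(q,\tau)\ge-C$, and (4.2) gives $h(q,\frac14)\le C+\frac12D(q,\frac14)$. To bound $D$, use $\nabla u=\nabla N*(\rho1_{B_1(p)})+O_K(1)$ on $B_{1/2}(p)$. ∎

**Lemma 4.2 (convex hull property).** *If $u_j$ is tame and $h_j\to\infty$, then $S\cap B\subset\operatorname{conv}(S\cap\partial B)$ for every bounded Lipschitz domain $B$.*

*Proof.* Otherwise there are $p\in S\cap B$ and a smooth convex $\Phi$ that vanishes near $S\cap\partial B$ and has $D^2\Phi(p)>0$. Take $X=\nabla\Phi$ in (4.4). The right side is bounded, since $\rho_j$ is bounded near $\partial B\cap\operatorname{supp}X$. So $\iint\rho_j\rho_j/|x-y|$ is bounded near $p$, contradicting Lemma 4.1. ∎

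**Lemma 4.3 (small mass).** *For each $K$ there is $\epsilon_K>0$ such that $\mu^*(p,r)\le K$ and $\mu(p,r)\le\epsilon_K$ imply $r^2\rho(p)\le1$.*

*Proof.* Otherwise there is a tame sequence with $\epsilon=\rho_j(B_4)\to0$ and $\rho_j(0)\ge1/16$. By (4.3), $h_j\to\infty$, so $0\in S$. We drop the index $j$ from the solutions.

By the Hardy–Littlewood inequality there is $s\in(1,2)$ such that
$$\rho\big(B_4\cap\{||x|-s|\le\tau\}\big)\le C\epsilon\tau\quad\text{for all }\tau>0 .$$
Put $B=B_s$ and $d(x)=s-|x|$. For $x\in B$ and $d(x)\le\tau\le2$, we have $\mu(x,\tau)\le C\epsilon$. Hence
$$\mu^*(x,d(x))\le C,\qquad h(x,d(x))\ge h_j-C+\tfrac34\log(2/d(x)).\tag{4.5}$$

Let $x_0$ minimize $d$ on the nonempty compact set $\{e^{-u}\le d/8\}$, and put $\tau_0=d(x_0)$. Where $d<\tau_0$ we have $\rho\le64d^{-2}$. Where $d<\tau_0/2$, (4.3) and (4.5) improve this to $\rho\le Cd^{-1/2}$.

The pairs in $B\times B^c$ at distance less than $\tau\le1$ therefore have $\rho\rho$-measure at most $C\epsilon^2\tau^2$. Their measure is at most $C\tau^{7/2}$ if $\tau<\tau_0/2$.

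Now take $X=\nabla\sqrt{|x-x_0|^2+\tau_0^2}$ in (4.4). Summing over dyadic scales, the right side is at most $C+C\epsilon\log(2/\tau_0)$. The left side is at least $c\tau_0^{-1}\iint_{B_{\tau_0}(x_0)^2}\rho\rho/|x-y|$. Lemma 4.1 then contradicts (4.5). ∎

**Lemma 4.4.** *For each $K$ there is $H$ with the following property. Let $\Gamma$ be a sphere, and put*
$$\ell=\operatorname{dist}(\cdot,\Gamma)+e^{-u},\qquad\tau=\ell(p),\qquad Z=B_{H\tau}(p)\cap\{\operatorname{dist}(\cdot,\Gamma)<4\tau\}.$$
*Suppose that $\Gamma$ has radius at least $H\tau$, that $\rho(Z)\le K\tau$, and that $\ell\ge\tau$ and $\mu^*(\cdot,\tau)\le K$ on $Z$. Then $h(p,\tau)\le H$.*

*Proof.* Otherwise let $H\to\infty$ and rescale to $\tau=1$. We obtain a tame sequence with $h_j\to\infty$, $\Gamma_j\to\{x_3=0\}$ and $p_j\to p$, where $0\le p_3\le1$.

Since $u_j(p_j)\ge0$, we have $p\in S$. Since $\ell\ge1$, the set $S$ misses $\{|x_3|<1/2\}$. Moreover $\nu(\{|x_3|<4\})\le K$, so Lemma 4.3 shows that $S\cap\{|x_3|\le2\}$ is bounded. This contradicts Lemma 4.2 for a wide cylinder between the heights $0$ and $2$. ∎

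The next lemma is a maximal inequality with no loss in the leading constant.

**Lemma 4.5.** *Let $\sigma_j\rightharpoonup\sigma$ be positive measures on $\mathbb R$, each $\sigma_j$ having bounded density. Suppose the distribution function of $\sigma$ has derivative $\lambda<\lambda'$ at $s$. Then there are $s_j\to s$ and $r>0$ such that, for large $j$, the averages $\lambda_j(a)=\sigma_j[s_j-a,s_j+a]/2a$ satisfy*
$$\lambda_j\le C\lambda'\ \text{ on }(0,r],\qquad\int_\tau^{\tau'}\lambda_j(a)\frac{da}a\le\lambda'\Big(\log\frac{\tau'}\tau+C\Big)\quad(0<\tau<\tau'\le r).$$
*The constant $C$ is absolute.*

*Proof.* Take $s=0$. Choose $r$ small. Then choose $r_j\to0$ so slowly that $\sigma_j[-a,a]\le2\lambda'a$ for $r_j\le a\le2r$, and $r_j^{-1}\sigma_j(r_j\,\cdot)\rightharpoonup\lambda\,dz$. If $|s_j|\le r_j$, this settles the range $a\ge r_j$. So we may rescale, assume $\sigma_j\rightharpoonup\lambda\,dz$, restrict these measures to $[-2,2]$, and consider only $a\le1$.

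Let $p_j=-\log|\cdot|*(\sigma_j-\lambda\,dz)$. These functions are continuous and tend to $0$ in $L^1((1+z^2)^{-1}dz)$. Truncating the kernel shows that $\liminf\min_{[-1,1]}p_j\ge0$. If $\epsilon_j\to0$ slowly, then $p_j+\epsilon_jz^2$ attains its minimum over $[-1,1]$ at a point $s_j\to0$, and $p_j(s_j)\to0$.

Let $P_\tau$ be the Poisson kernel. Use minimality on $|z-s_j|<1/2$ and $L^1$ convergence elsewhere. Uniformly in $\tau>0$, this gives
$$\tfrac12\int\log\Big(1+\frac{\tau^2}{(z-s_j)^2}\Big)(d\sigma_j-\lambda\,dz)=p_j(s_j)-P_\tau*p_j(s_j)\le o(1)\tau .$$
By the layer-cake formula,
$$\frac2\pi\int_0^\infty\frac{\lambda_j(a\tau)}{1+a^2}\,da\le\lambda'\quad\text{for all }\tau>0 .$$
This implies $\lambda_j\le C\lambda'$. Integrating it against $d\tau/\tau$ gives the second estimate, because $\int|\log a|(1+a^2)^{-1}da<\infty$. ∎

**Proposition 4.6.** *There is a universal $\delta_0>0$ such that the following holds for every tame sequence with $0\in S$. Put*
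$$m_0=1+\max\Big(\delta_0,\ \limsup\frac{h_j}{\sup u_j}\Big).$$

1. *If $h_j\to\infty$, then $\nu(B_r)\ge4\pi m_0r$ for all $r$. If equality holds for all $r$, then $S$ is a line and $\nu=2\pi m_0\mathcal H^1|_S$.*
2. *If $h_j$ is bounded, then $S\cap\partial B_s=\emptyset$ for almost every $s$.*

*Proof.* Fix a countable base of balls $O$ with $\nu(\partial O)=0$. For almost every $s$, the functions $\nu(B_s)$ and $\nu(O\cap B_s)$ all have finite derivatives. Fix such an $s$. By Lemma 4.3, each $p\in S\cap\partial B_s$ has $\nu(\overline B_r(p))\ge cr$ for small $r$, with $c$ independent of $p$. Hence $S\cap\partial B_s$ is finite.

Choose $O\ni p$ whose closure contains no other point of this set. We claim that
$$\frac d{ds}\nu(O\cap B_s)\ge2\pi m_0.\tag{4.6}$$

Take any $m'>1$ such that $2\pi m'$ exceeds this derivative. Apply Lemma 4.5 to the images of $\rho_j1_O$ under $x\mapsto|x|$. Let $p_j$ minimize $\operatorname{dist}(\cdot,\partial B_{s_j})+e^{-u_j}$ on $\overline O$, and let $\tau_j$ be the minimum. Then $\tau_j\to0$ and $p_j\to p$.

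There is $r'>0$ such that, for $\tau_j\le\tau\le r'$, the shell bound of Lemma 4.5 gives $\mu^*(\cdot,\tau)\le Cm'$ at all points near $p$ within $4\tau$ of $\partial B_{s_j}$. So Lemma 4.4 applies, and $h(p_j,\tau_j)\le C(m')$. The ball $B_a(p_j)$ lies in the shell of half-width $a+\tau_j$. Thus (4.2) and Lemma 4.5 give
$$h(p_j,\tau)\le C(m')+(m'-1)\log(\tau/\tau_j),\qquad\tau_j\le\tau\le r'.\tag{4.7}$$

By (4.3), it follows that $\rho_j\ge c(m')\tau^{-2}(\tau_j/\tau)^{2(m'-1)}$ on $\partial B_\tau(p_j)$. Integrate this over the shell of half-width $\tau_j$, whose mass in $O$ is at most $Cm'\tau_j$. We obtain
$$\int_4^{r'/\tau_j}a^{-2(m'-1)}\frac{da}a\le C(m').$$
The constant is universal for $m'\le2$. Letting $j\to\infty$ gives $m'\ge1+\delta_0$.

Also $\log(1/\tau_j)\le\sup u_j$. So (4.7) at $\tau=r'$ gives $h_j\le O(1)+(m'-1)\sup u_j$. This proves (4.6).

(1) By Lemma 4.2, every sphere $\partial B_s$ meets $S$ at least twice. Integrating (4.6) gives the inequality. In the case of equality, almost every sphere meets $S$ exactly twice. Lemma 4.2 then puts $S\cap B_s$, including $0$, on the segment joining those two points. Hence $S$ is a line, and (4.6) determines $\nu$.

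(2) Suppose $p\in S\cap\partial B_s$ with $s$ as above, and put $h_\infty(r)=\lim h_j(p,r)$. This function is Lipschitz in $\log r$ near $r=0$. By (4.3),
$$\nu\ge c|y-p|^{-2}e^{-2h_\infty(|y-p|)}\,dy\quad\text{near }p.$$
Integrating over thin shells about $\partial B_s$ gives $\int_0e^{-2h_\infty}\,dr/r<\infty$. Hence $h_\infty(r)\to+\infty$ as $r\to0$.

Applying (1) to diagonal sequences of rescalings at $p$, we get $\liminf_{r\to0}\nu(B_r(p))/4\pi r\ge1+\delta_0$. Then (4.2) gives $h_\infty(r)\to-\infty$, a contradiction. ∎

## 5. Spheres and filaments

Let $n=3$ and $u\le0$, and assume (L). Unless another centre is shown, we regard $\mu,\mu^*,h,E$ as functions of $t$ with centre $0$. By (3.1),
$$\int_0^t(\mu+\mu^*)\le C(1+t).\tag{5.1}$$
The function $u(x)-\int(N(x-y)-N(y))\rho(y)\,dy$ is harmonic and grows sublinearly in mean. It is therefore constant, and (4.1) holds. Every tame sequence of blow-downs $u(R_j\,\cdot)+\log R_j$ has $0\in S$.

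**Proposition 5.1 (spheres).** *If $\mu^*$ and $h$ are both bounded along some sequence $t_j\to\infty$, then $u$ is radial and strictly decreasing about a point, and $\mu\to1$.*

*Proof.* *The blow-down.* By Proposition 4.6(2), some sphere misses $S$. Pohozaev's identity expresses $D$ through $\mu$ and boundary integrals, so $E$ is bounded along the corresponding radii. By (4.2),
$$\int^\infty\langle(u_t+1)^2\rangle\,dt<\infty .$$
In particular $\int^\infty(\mu-1)^2<\infty$, and $\mu^*$ is bounded.

Now take any sequence along which $h$ is bounded. The limit of the blow-downs has the form $\varphi(\omega)-\log r$, where $\omega=x/|x|$. It is smooth near some sphere, and hence on $\mathbb R^3\setminus\{0\}$. Lemma 4.3 gives $S=\{0\}$.

Thus $-\Delta_{\mathbb S^2}\varphi+1=e^{2\varphi}$. Conformal metrics of curvature one on $\mathbb S^2$ are Möbius pull-backs of the round metric. So $e^{-\varphi}=q:=\cosh\vartheta+s\sinh\vartheta$, where $s=\omega\cdot e$ for a unit vector $e$. The flux of $T$ through $\partial B_1$ vanishes for each blow-down, hence for the limit. If $\vartheta\neq0$, its $e$-component is
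$$2\pi\int_{-1}^1\Big[\frac{(1-s^2)\sinh\vartheta}q+s\,\frac{1-(1-s^2)\sinh^2\vartheta}{2q^2}\Big]ds=4\pi\coth\vartheta\,(\vartheta\coth\vartheta-1)\ne0 .$$
Hence $\varphi=0$. So $0$ is the only finite limit point of the continuous function $h$. It follows that $h\to0$, that the blow-downs converge to $-\log|x|$ in $C^2_{\rm loc}(\mathbb R^3\setminus\{0\})$, and that $\mu\to1$.

*Decay.* Let $\tilde u=u-\langle u\rangle$, and let $a(t)$ be the supremum of $|\tilde u|$ on $[t-1,t+1]\times\mathbb S^2$. We claim that for some $l$ and all large $t$,
$$a(t)\le\tfrac12\sup_{|s-t|\le l}a(s).$$
Otherwise, normalized translates of $\tilde u$ converge to a bounded nonzero solution of $\phi_{tt}+\phi_t+\Delta_{\mathbb S^2}\phi+2\phi=0$ with zero spherical means. Separation of variables gives $\phi=b\cdot\omega$.

The flux of $T$ vanishes both for $u$ and for the radial function $\langle u\rangle$. Subtracting and passing to the limit gives $0=\int_{\mathbb S^2}(\phi\,\omega-\nabla\phi)=-\frac{4\pi}3b$, a contradiction. Hence $\tilde u=O(r^{-2\gamma})$ for some $\gamma\in(0,\frac12)$.

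*Moving planes.* Put $w_\lambda=u(x)-u(2\lambda-x_1,x_2,x_3)$ on $\{x_1>\lambda\}$. By the decay and gradient estimates, $|w_\lambda|\le C_\lambda(x_1-\lambda)|x|^{-1-2\gamma}$ at infinity. Where $w_\lambda>0$, we have $-\Delta w_\lambda\le2\rho w_\lambda$.

Let $\xi=x-(\lambda-1)e_1$ and $\psi=\xi_1|\xi|^{-1-\gamma}$. Then $-\Delta\psi=(2+\gamma-\gamma^2)|\xi|^{-2}\psi$. Since $|x|^2\rho\to1$, this exceeds $2\rho\psi$ in the part of the half-space outside a ball $B_{R_0}$, uniformly for $\lambda$ bounded below. So a positive supremum of $w_\lambda/\psi$ can be attained only in $\overline B_{R_0}$.

It follows that $w_\lambda\le0$ for large $\lambda$. Decrease $\lambda$ to the critical value, which is finite because $u\to-\infty$. There $w_\lambda\equiv0$; otherwise the strong maximum principle and Hopf's lemma on $\overline B_{R_0}$ would let us continue. This holds in every direction, and all the resulting planes contain the maximum point of $u$. ∎

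We call the remaining case of (L) the *filament case*.

**Proposition 5.2 (filaments).** *In the filament case $\mu$ is bounded, and $m=\liminf\mu\ge1+\delta_0$. There is $\delta>0$ for which the following hold, where*
$$\rho_R=R^2\rho(R\,\cdot),\qquad\Omega_R=\{\rho_R>R^{-\delta}\},\qquad L=\log R.$$

1. *For large $R$, $x\in B_1$ and $\tau\ge R^{-\delta}$,*
$$\rho_R(B_\tau(x))\le C\tau,\qquad\int_{B_1}\frac{\rho_R(y)}{|x-y|}dy\le CL.$$
2. *For large $R$, $p\in\Omega_R\cap B_1$ and $R^{-\delta}\le\tau\le1$,*
$$\rho_R(B_\tau(p))\ge\tfrac9{10}\cdot4\pi m\tau,\qquad\iint_{B_\tau(p)^2}\frac{\rho_R\rho_R}{|x-y|}\ge cL\tau.$$
3. *Let $\eta(R)=R^{-1}+\int_{\mathbb R}e^{-|s|}|\mu(\log R+s)-m|\,ds$. Then*
$$\liminf_{t\to\infty}\frac1t\int_0^t\eta(e^s)\,ds=0.$$
*If $\eta(R_j)\to0$, then along a subsequence $\rho_{R_j}\rightharpoonup2\pi m\mathcal H^1|_{\Sigma_\infty}$ for a line $\Sigma_\infty$ through $0$. The sets $\Omega_{R_j}$ converge locally to $\Sigma_\infty$. Up to constants, $u(R_j\,\cdot)\to-m\log\operatorname{dist}(\cdot,\Sigma_\infty)$ in $L^1_{\rm loc}$.*

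*Proof.* For each $K$, we have $h\to\infty$ along the set $\{\mu^*\le K\}$. The blow-down at time $t$ is bounded above by $t$. Proposition 4.6(1) therefore gives, along this set,
$$\mu\ge1+\max(\delta_0,h/t)-o(1).\tag{5.2}$$
By (5.1), the set has lower density at least $1-C/K$. Since $\dot h\ge-1$ everywhere, $\kappa=\liminf h/t$ is positive. It is finite by (L).

On a unit ball, test the equation with a cutoff times $u-\langle u\rangle$, and use Poincaré's inequality and $ue^{2u}\ge-1$. After scaling, for $|x|\le R$ and $1\le r\le R$ we get
$$h(x,2r)\,\mu(x,r)\le C\big(1+D(x,2r)+\mu(x,2r)\big)\le CL.\tag{5.3}$$
The last step uses (L). Taking $x=0$ shows that $\mu$ is bounded. So (5.2) holds at all large times. Since the mean of $\mu$ over $[0,t]$ is $1+h/t+o(1)$, we conclude that $m=1+\kappa\geq1+\delta_0$. The first assertion of (3) also follows.

Next, $h(x,R)\ge(\kappa-o(1))L$ for $|x|\le R$. Decrease $r$ from $R$. As long as $h(x,2r)\ge\kappa L/2$, (5.3) bounds $\mu(x,r)$, and hence $\dot h$. For small $\delta$ we obtain
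$$\mu(x,r)\le C,\qquad h(x,r)\ge(\kappa-C\delta)L\qquad(R^{1-\delta}\le r\le R).$$
Together with (4.3), this proves (1).

For (2), take any sequence of such balls and rescale them to unit size. The resulting sequence is tame. Its density at the centre is at least $R^{-3\delta}\gg e^{-2h_j}$, so $0\in S$. Now apply Proposition 4.6(1), with $m_0\ge m-C\delta$, and Lemma 4.1.

Finally, if $\eta(R_j)\to0$, then $\nu(B_r)=4\pi mr$ for all $r$, while $m_0\ge m$. This is the equality case of Proposition 4.6(1). Off $S$ we have $\rho_R\le Ce^{-2h}\ll R^{-\delta}$ locally. The limit of $u(R_j\,\cdot)$ is determined by (4.1), since the tails are uniformly small. ∎

## 6. The equation for midpoints of chords

We now treat two cases together.

- *Sheets*: alternative (P), in any dimension. Put $d=n-1$, $Y_R=Y(R)$, $\eta(R)=1/R$ and $\delta=1$.
- *Filaments*: put $n=3$, $d=1$ and $Y_R=1$, with $\eta$ and $\delta$ as in Proposition 5.2.

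Let $L=1$ for sheets and $L=\log R$ for filaments. Define
$$u_R=u(R\,\cdot)/Y_R,\quad\rho_R=-\Delta u_R,\quad c_R=R^{-\delta}/Y_R,\quad\Omega_R=\{\rho_R>c_R\}.$$

Call a sequence $R_j$ *good* if $\eta(R_j)\to0$. Along a subsequence, $\Omega_{R_j}$ then converges locally to a $d$-dimensional subspace $\Sigma_\infty$. Moreover $\rho_{R_j}\rightharpoonup\nu=\lambda\mathcal H^d|_{\Sigma_\infty}$, where $\lambda=2\sqrt n$ or $2\pi m$. In both cases
$$\int_{B_1}|x-y|^{2-n}\rho_R(y)\,dy\le CL\qquad(x\in B_1).\tag{6.1}$$
For sheets this follows from the $C^{1/2}$ bound, which gives $\rho_R(B_r(x))\le Cr^{n-3/2}$. Constants below may depend on $u$, but not on the sequence.

### Measuring asymmetry

Let $\Pi$ be an oriented hyperplane, and let $x^*$ be the reflection of $x$ in $\Pi/R$. A *chord* $I$ is a component of $\{\rho_R>c\}\cap\ell$, where $c>c_R$ and $\ell$ is a line perpendicular to $\Pi$. Give the chords the measure
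$$dI=|I|\,dc\,d\ell\times\text{counting measure}.$$
Then $\int\langle\phi\rangle_I\,dI=\int\phi\,(\rho_R-c_R)^+$ wherever the chords are bounded. Here $\langle\cdot\rangle_I$ is the mean over $I$.

Let $\alpha(I)$ be the signed distance from the midpoint of $I$ to $\Pi/R$. Define
$$a(R,\Pi)^2=\int_{I\subset B_1}\alpha^2\,dI,\qquad A(R,\Pi)=\int_{B_1}|u_R(x)-u_R(x^*)|\,dx.$$
For an affine $d$-plane $\Sigma$, put
$$b(R,\Sigma)=\min\Big(1,\ \sup_{\Pi\supset\Sigma}(a+A)(R,\Pi)\Big).$$
For sheets, we instead set $b=1$ unless $\Omega_R\cap B_1$ lies within distance $1/2$ of $\Sigma/R$. This excludes hyperplanes perpendicular to the sheet. For filaments, scaling gives $b(R/K,\Sigma)\le K^3b(R,\Sigma)$ for all $R$ and $K\geq1$.

Write the orthogonal projection onto $\Sigma$ as $x\mapsto P_\Sigma x+p_\Sigma$, and set
$$d_R(\Sigma,\Sigma')=\min\big(1,\ \|P_\Sigma-P_{\Sigma'}\|+|p_\Sigma-p_{\Sigma'}|/R\big).$$
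Then $d_R\le d_{R/K}\le Kd_R$. Along a good sequence, uniformly in $\Sigma$,
$$c\,d_R(\Sigma,\Sigma_\infty)-o(1)\le b(R,\Sigma)\le C\,d_R(\Sigma,\Sigma_\infty)+o(1).\tag{6.2}$$
Indeed, chords transverse to $\Sigma_\infty$ shrink to points, so in such directions $a^2$ tends to $\int_{B_1}\operatorname{dist}(\cdot,\Pi/R)^2d\nu$. For a line $\Sigma$, the lower bound uses two orthogonal normals that make angles of at least $\pi/4$ with $\Sigma_\infty$. The upper bound for $A$ holds because the limit of $u_R$ is symmetric and $\nabla u_R$ is bounded in $L^1_{\rm loc}$. The last fact also makes $A$ locally Lipschitz in the hyperplane.

### Linearization

Let $R_j$ be good. Suppose that $\Pi_j/R_j$ converges to a hyperplane containing $\Sigma_\infty$, and that
$$(a+A)(R_j,\Pi_j)\le\beta_j\to0,\qquad\beta_j>0.$$
After rigid motions tending to the identity, we have coordinates $x=(x',z)\in\mathbb R^{n-d}\times\mathbb R^d$ with $\Sigma_\infty=\{x'=0\}$ and $\Pi_j/R_j=\{x_1=0\}$. We usually omit $j$.

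Let $Q=\{|x'|<\frac12,\ |z|<\frac12\}$ and $Q'=\frac9{10}Q$. Every chord meeting $Q$ lies in $Q$ and has a well-defined coordinate $z(I)$. From now on we integrate only over these chords.

The function $f=\alpha/\beta$ has $L^2(dI)$ norm at most one. Define its weak limit $F\in L^2(\nu|_Q)$ by $\int f\phi(z)\,dI\to\int F\phi\,d\nu$ for continuous $\phi$.

Define an affine function $\mathsf PF$ as follows. For sheets, it is the first-order Taylor polynomial of $F$ at $0$; we will show that $F$ is smooth there. For filaments, it is the affine function having the same means as $F$ on the two intervals $\pm(\frac14,\frac13)$.

**Proposition 6.1.** *We have $|\mathsf PF|\le C$. For every $K\ge10$,*
$$\limsup\frac{(a+A)(R_j/K,\Pi_j)}{\beta_j}\le\frac CK\limsup\frac{A(R_j,\Pi_j)}{\beta_j}+C_K|\mathsf PF| .$$

*Proof.* **Step 1: the kernel.** For chords on distinct lines define
$$k(I,J)=-\frac{\langle\partial_1N(x-y)\rangle_{I\times J}}{\alpha(I)-\alpha(J)},$$
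extended by continuity when the denominator vanishes. It is symmetric, and
$$c\operatorname{diam}(I\cup J)^{-n}\le k(I,J)\le C\langle|x-y|^{-n}\rangle_{I\times J}.\tag{6.3}$$

To see this, let $s_0=\alpha(I)-\alpha(J)>0$. Regard $-\partial_1N(x-y)$ as an odd function $\zeta(s)$ of $s=x_1-y_1$. Its mean over $I\times J$ is
$$\int_0^\infty\zeta(s)\big(p(s-s_0)-p(s+s_0)\big)\,ds,$$
where $p$ is an even probability density, nonincreasing on $(0,\infty)$. On the support of the integrand, $\zeta(s)\ge cs\operatorname{diam}(I\cup J)^{-n}$. This gives the lower bound.

For the upper bound, pair $(x,y)$ with their reflections in the midpoints of $I$ and $J$. Then use $|\nabla N(\xi)-\nabla N(\tilde\xi)|\le C|\xi-\tilde\xi|(|\xi|^{-n}+|\tilde\xi|^{-n})$.

**Step 2: the equation.** Put $\rho_1=(\rho_R-c_R)^+1_Q$, $u_1=N*\rho_1$ and $u_0=u_R-u_1$. The function $u_R$ takes equal values at the two ends of a chord, so $\langle\partial_1u_R\rangle_I=0$. Equivalently,
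$$\int k(I,J)\big(f(I)-f(J)\big)\,dJ=g(I),\qquad g(I)=\beta^{-1}\langle\partial_1u_0\rangle_I .\tag{6.4}$$
The integral converges absolutely, since $\rho_1$ is bounded for each $j$.

In $Q$ we have $-\Delta u_0=\min(\rho_R,c_R)$. This is bounded by $c_R$ and, by Theorem 3, has Lipschitz constant at most $CRc_R$. Its contribution to $D^2u_0$ on $Q'$ is therefore $O(c_R\log R)=o(1)$. So $D^2u_0$ converges uniformly on $Q'$ to the Hessian of a harmonic function. Let $q(z)=\lim\partial_1^2u_0(0,z)$.

Put $w_i(x)=u_i(x)-u_i(x^*)$. The reflection of a chord $I$ is $I-2\alpha(I)e_1$. Hence
$$|w_1(x)|\le C\big(\Theta(x)+\Theta(x^*)\big),\qquad\Theta(x)=\int|\alpha(I)|\,\langle|x-\cdot|^{1-n}\rangle_I\,dI.$$
Thus $w_1/\beta$ is bounded in $L^p(Q)$ for $p<n/(n-1)$. It converges in $L^1(Q)$ to
$$W_1=-2\,\partial_1N*(F\,\nu|_Q).$$

By (6.1) and Schur's test, the kernel $|x-y|^{1-n}$ maps $L^2(\rho_1)$ to $L^2(Q)$, and $L^2(Q)$ to $L^2(\rho_1)$, with norm $O(\sqrt L)$. So $\|w_1\|_{L^2(Q)}\le C\sqrt L\beta$.

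Next, $|\Delta w_0|\le2R^{-\delta}|w_0+w_1|$ in $Q$, and $\|w_0\|_{L^1(Q)}\le C\beta$. Interior estimates give $\|\Delta w_0\|_{L^2}\le CR^{-\delta}\sqrt L\beta$ near $\overline{Q'}$. Consequently $w_0/\beta$ converges there to a harmonic function $W_0$ that is odd in $x_1$, and $\nabla(w_0/\beta-W_0)\to0$ in $L^2(\rho_1|_{Q'})$.

The even part of $u_0$ contributes nothing to $\langle\partial_1u_0\rangle_I$ when $I$ is centred. We conclude that
$$g=qf+\tfrac12\partial_1W_0(0,z)+o(1)\quad\text{in }L^2(dI)\text{ on }Q'.\tag{6.5}$$

Put $W=W_0+W_1$. Then $\|W\|_{L^1(Q')}\le\limsup A(R,\Pi)/\beta$. Scaling gives
$$\frac{A(R/K,\Pi)}\beta\to K^{d+2}\int_{B_{1/K}}|W|,\qquad\frac{a(R/K,\Pi)^2}{\beta^2}\le2K^{d+2}\int_{|z|\le2/K}f^2\,dI.\tag{6.6}$$

**Step 3: the energy inequality.** Let $\mathcal E(\phi)=\iint k(I,J)(\phi(I)-\phi(J))^2\,dI\,dJ$. Let $\chi(z)$ be a smooth cutoff supported in $|z|<0.45$. Take $\phi=f$, or $\phi=(\pm f-\Lambda)^+$ with $\Lambda\ge0$. Testing (6.4) with $\chi^2\phi$ gives
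$$\mathcal E(\chi\phi)\le C+\iint k\,|\phi(I)\phi(J)|\,(\chi(I)-\chi(J))^2\,dI\,dJ\le C_\chi L.\tag{6.7}$$
The last step uses $\int k(I,J)|z(I)-z(J)|^2dJ\le CL$, which follows from (6.1) and (6.3).

**Step 4: sheets.** Divide $\{|z|\le0.4\}$ into cubes of small side $r$. For large $j$, the chords over each cube have measure comparable to $r^{n-1}$. By (6.3) and (6.7), $f$ differs from its means over these cubes by $O(\sqrt r)$ in $L^2$. So $f^2dI\rightharpoonup F^2d\nu$ there.

Off the diagonal, $k\to k_\infty=|\mathbb S^{n-1}|^{-1}|z-\tilde z|^{-n}$. Test (6.4) with a smooth function supported in $|z|<\frac13$. The pairs with $|z-\tilde z|<r$ contribute $O(r^{1/4})$, by Cauchy–Schwarz, (6.7) and $\rho_R(B_r)\le Cr^{n-3/2}$. So we may pass to the limit.

Up to a constant, $u_R\to-\frac\lambda2|x_1|$. Therefore $q=-\int_{\Sigma_\infty\setminus Q}k_\infty\,d\nu$. Extend $F$ by zero. Then (6.4) and (6.5) become
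$$\mathrm{p.v.}\int_{\Sigma_\infty}k_\infty\,(F(z)-F(\tilde z))\,d\nu(\tilde z)=\tfrac12\partial_1W_0(0,z)$$
in distributions on $|z|<\frac13$.

On $\{x_1>0\}$, $W_1$ is the Poisson integral of $\lambda F$, so the left side equals $-\frac12\partial_1W_1(0^+,z)$. Thus $W$ has zero normal derivative. Its even extension from $\{x_1>0\}$ is harmonic in $B_{1/3}$ and has trace $\lambda F$. Hence $|\mathsf PF|\le C$, and on $B_{1/4}$,
$$|W(x)|+|F(z)|\le C|\mathsf PF|+C|x|^2\|W\|_{L^1(Q')}.$$
Now (6.6) proves the proposition for sheets.

**Step 5: filaments.** We use Lemma 6.2 below, whose proof is independent of this one. With (6.7), it shows that $F$ is continuous and that $f-F(z)\to0$ in $L^2(dI)$ on $|z|\le0.4$.

Let $\Lambda$ exceed the absolute values of the two means that define $\mathsf PF$. There are intervals $Z_\pm\subset\pm(\frac14,\frac13)$ on which $|F|<\Lambda$. Choose $\chi$ equal to one between them, with $\chi'$ supported in their interiors. Let $\phi=(\pm f-\Lambda)^+$. The first inequality in (6.7) gives
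$$\mathcal E(\chi\phi)\le C_\chi+C_\chi L\int_{z\in Z_+\cup Z_-}\phi^2\,dI=o(L).$$
By Lemma 6.2, $\chi\phi$ converges to a constant, which must be zero. Hence $|F|\le C|\mathsf PF|\le C$ on $|z|\le\frac14$.

The part of $W_1$ generated by $|z|\le\frac14$ therefore has $L^1(Q)$ norm at most $C|\mathsf PF|$. The rest of $W$ is harmonic in $B_{1/4}$ and odd in $x_1$. On $B_{1/8}$ it is bounded by $C|x|\,(\|W\|_{L^1(Q')}+|\mathsf PF|)$. Again (6.6) concludes the proof. ∎

**Lemma 6.2.** *In the filament case, let $\phi_j$ be bounded in $L^2(dI)$, with $\limsup\mathcal E(\phi_j)/L\le M$. Then, along a subsequence, $\phi_j-\phi_\infty(z)\to0$ in $L^2(dI)$ on $|z|\le0.4$, where*
$$|\phi_\infty(z)-\phi_\infty(\tilde z)|^2\le CM|z-\tilde z|.$$

*Proof.* Write $\rho$ for $\rho_R$ and $\Omega$ for $\Omega_R$. We use Proposition 5.2(1) and (2) throughout. Let $0<\delta'\ll\delta$; it will be fixed in (b) and (c).

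**(a) Interactions are nearly parallel to the axis.** For $p\in\Omega\cap Q'$ and $R^{-\delta'}\le\tau\le\frac1{100}$, we claim that
$$\iint_{B_\tau(p)^2}\frac{|x'-y'|^2}{|x-y|^3}\rho\rho\le C\sqrt{\delta'}\,L\tau.\tag{6.8}$$
Use (4.4) on the whole space with $X=\chi\nabla\Phi$. Here $\chi\in C_c^\infty(Q)$ is nonnegative and equals one on $\frac{19}{20}Q$, and
$$\Phi=\sqrt{\tau^2+|x'-p'|^2+\delta'(z-z(p))^2}.$$

The right side is at most $C\delta'^{-1/2}\log(1/\tau)\le C\sqrt{\delta'}L$. On the left, the term containing $\nabla\Phi(x)-\nabla\Phi(y)$ is nonnegative, and it dominates $c/\tau$ times the left side of (6.8).

It remains to bound the term containing $\chi(x)-\chi(y)$. Pairs at distance at least $\frac1{100}$ contribute $O(1)$. For the other pairs, both points stay away from $p$. There $|\nabla\Phi|\le\sqrt{\delta'}+o(1)$ outside a set of mass $o(1)$. By (6.1), these pairs contribute at most $C\sqrt{\delta'}L$. This proves (6.8).

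**(b) Chords in $Q'$ are shorter than $\tau=R^{-\delta'}$.** Otherwise let $p$ be the midpoint of a chord of length at least $\tau$. Consider the radii $s=10^{-i}\tau\ge R^{-\delta}$ with $i\ge2$.

For each such $s$, place $c\tau/s$ disjoint pairs of balls of radius $s$ in $B_\tau(p)$, with centres on the chord at distance $5s$. Each ball has mass at least $cs$. So each $s$ contributes at least $c\tau$ to the left side of (6.8). The total is at least $c(\delta-\delta')L\tau$, a contradiction for small $\delta'$.

**(c) The filament continues in both directions.** Let $p\in\Omega\cap Q'$ and $R^{-\delta'}\le\tau\le R^{-\delta'/2}$. We claim that $\Omega\cap B_{3\tau}(p)$ contains a point with $z\ge z(p)+\tau$, and a point with $z\le z(p)-\tau$.

By symmetry it suffices to find the first. Rescale to $p=0$ and $\tau=1$, and suppose $\Omega\cap B_3\subset\{z<1\}$. Use (4.4) with $X=\xi e_3$, where $\xi\in C_c^\infty(B_2)$, $\partial_z\xi\ge0$ on $\{z<1\}$, and $\partial_z\xi\ge1$ on $B_{1/2}$. The right side is $O(1)$. So is the contribution of the pairs not contained in $\Omega\cap B_3$. Therefore
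$$\iint_{B_{1/4}^2}\frac{(z(x)-z(y))^2}{|x-y|^3}\rho\rho\le C+C\iint_{B_3^2}\frac{|x'-y'|}{|x-y|^2}\rho\rho\le C\delta'^{1/4}L,$$
by Cauchy–Schwarz, (6.8) and (6.1). Adding (6.8) contradicts Proposition 5.2(2) for small $\delta'$. We now fix $\delta'$.

**(d) Choice of scale.** There are at least $cL$ dyadic values of $\tau$ in the range of (c). By the lower bound in (6.3), one of them satisfies
$$\tau^{-3}\iint_{\operatorname{diam}(I\cup J)\le300\tau}|\phi_j(I)-\phi_j(J)|^2\,dI\,dJ\le CM+o(1).\tag{6.9}$$

Call a height $z_0$ *simple* if $\rho(Q\cap\{|z-z_0|<100\tau\})\le600\pi m\tau$. The mean of this mass over any fixed interval of heights is $(400\pi m+o(1))\tau$. So the simple heights become dense as $j\to\infty$.

At a simple height, any two points of $\Omega\cap Q'$ with $|z-z_0|\le3\tau$ are within $194\tau$ of each other. Otherwise the slab would contain two disjoint balls of radius $97\tau$, of total mass more than $698\pi m\tau$.

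**(e) Chaining.** For $p\in\Omega$ with $|z(p)|\le0.44$ in $Q$, let $\bar\phi(p)$ be the mean of $\phi_j$ over the chords meeting $B_\tau(p)$. These chords have measure at least $c\tau$, and by (b) they lie in $B_{2\tau}(p)$. By (6.9), $\phi_j(I)$ differs from the value of $\bar\phi$ at the midpoint of $I$ by $O(\tau)$ in $L^2(dI)$.

Given two such points $p,\tilde p$ with $|z|\le0.4$, choose a simple height $z_0=z(p)+o(1)$. By (c), each point is joined to $\{|z-z_0|\le3\tau\}$ by a chain in $\Omega$. The steps of the chain have length at most $3\tau$ and advance $z$ by at least $\tau$. By (d), the two chains end within $194\tau$ of each other.

The neighbourhoods of the steps have bounded overlap. Cauchy–Schwarz and (6.9) give
$$|\bar\phi(p)-\bar\phi(\tilde p)|^2\le CM|z(p)-z(\tilde p)|+o(1).$$
The lemma follows from the Arzelà–Ascoli argument. ∎

## 7. Improvement of symmetry

**Lemma 7.1.** *There are constants $K$ and $C_1\geq1$ with the following property. For every $\epsilon>0$ there is $\eta_0>0$ such that, if $\eta(R)\le\eta_0$, $X>0$ and $b(R,\Sigma^0)\le X$, then some $d$-plane $\Sigma^1$ satisfies $d_R(\Sigma^0,\Sigma^1)\le C_1X$ and*
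$$b(R/K,\Sigma)\le\tfrac14X+\epsilon\,b(R,\Sigma)+C_1d_R(\Sigma,\Sigma^1)\quad\text{for all }d\text{-planes }\Sigma.\tag{7.1}$$

*Proof.* Suppose this fails along a good sequence. If $X_j$ stays away from zero, then (6.2) at the radii $R$ and $R/K$ shows that $\Sigma^1=\Sigma_\infty$ works, provided $C_1$ is large in terms of $K$. So assume $X_j\to0$. By (6.2), we can use rescaled coordinates in which $\Sigma^0=\{x'=0\}$.

Apply Proposition 6.1 to the hyperplanes $\{x_i=0\}$, $i\le n-d$, with $\beta=X$. This gives an $\mathbb R^{n-d}$-valued limit $\mathbf F$, characterized by
$$X^{-1}\int x'\phi(z)\rho_1\,dx\to\int\mathbf F\phi\,d\nu .$$
Define $\Sigma^1=\{x'=X\,\mathsf P\mathbf F(z)\}$. Then $d_R(\Sigma^0,\Sigma^1)\le CX$, with $C$ independent of $K$.

Let $\Sigma_j$ violate (7.1), and put $d_j=d_R(\Sigma_j,\Sigma^1)$. By (6.2) again, $d_j\to0$, and so
$$\beta_j=X_j+b(R_j,\Sigma_j)+d_j\to0.$$
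We can write $\Sigma_j=\{x'=X\mathsf P\mathbf F+\ell_j\}$, where $\ell_j$ is affine and $|\ell_j|\le Cd_j$. Any hyperplane $\Pi_j\supset\Sigma_j$ has the form $\{e_j\cdot(x'-X\mathsf P\mathbf F-\ell_j)=0\}$ with $|e_j|=1$.

Let $F$ be the limit associated with $(\Pi_j,\beta_j)$. The coordinate $z$ adapted to $\Pi_j$ differs from ours by $O(\beta_j)$. The distance to $\Pi_j$ is $o(1)$ on the support of $\rho_1$. So changing coordinates in the test function costs only $o(\beta_j)$, and
$$F=\lim\beta_j^{-1}\,e_j\cdot\big(X_j(\mathbf F-\mathsf P\mathbf F)-\ell_j\big).$$
Since $\mathsf P$ is a linear projection, $|\mathsf PF|\le C\lim d_j/\beta_j$. The Lipschitz dependence of $A$ gives $A(R_j,\Pi_j)\le C(X_j+d_j)$. Proposition 6.1 now yields
$$b(R_j/K,\Sigma_j)\le CX_j/K+C_Kd_j+o(\beta_j).$$
Choose $K$ with $C/K\le\frac18$, and then $C_1>C_K+1$. This contradicts the choice of $\Sigma_j$. ∎

### Proof of Theorems 1 and 2

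By Propositions 3.3, 5.1 and 5.2, it remains to prove symmetry and monotonicity for sheets and filaments, and to show that sheets have $\theta>0$.

**Iteration.** Put $M=K^3+1+C_1^2$. Fix $\epsilon$ with $\epsilon\le1/(2M)$ and $\epsilon(1+2C_1^2)\le\frac14$. Call $R$ *bad* if $\eta(R)>\eta_0$. For an integer $p\ge0$, say that $(X,p)$ *holds at $R$* if, for some $\Sigma^0$,
$$b(R,\Sigma)\le X+2C_1M^p\,d_R(\Sigma,\Sigma^0)\quad\text{for all }\Sigma.$$
The pair $(1,0)$ always holds. Suppose $(X,p)$ holds at a large radius $R$. At $R/K$ we then have the following.

- If $R$ is bad, which happens only for filaments, $(MX,p+1)$ holds by scaling.
- If $R$ is not bad and $p\ge1$, $(MX,p-1)$ holds by (7.1), with the same $\Sigma^0$.
- If $R$ is not bad and $p=0$, $(X/2,0)$ holds by (7.1), with $\Sigma^1$ in place of $\Sigma^0$.

Start from $(1,0)$. After $s$ steps, of which $s'$ are bad, we have
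$$X\le M^{2s'}2^{-(s-2s')}.$$

For sheets, start at large powers of $K$. For filaments, Proposition 5.2(3) and averaging give starting radii tending to infinity for which $s'=o(s)$ along the descent to any fixed radius. In both cases $X\to0$ during any fixed number of final steps. The planes used in those steps differ by $o(1)$.

Thus for each fixed large $R$ (a power of $K$, for sheets) there are $d$-planes $\Sigma_i(R)$ with $b(R,\Sigma_i(R))\to0$ as $i\to\infty$. Taking one $R$ far along a good sequence, (6.2) shows that these planes do not escape to infinity. Along a subsequence they converge to a $d$-plane $\Sigma$ that does not depend on $R$. By (6.2), $\Sigma$ is parallel to every $\Sigma_\infty$.

**Symmetry and monotonicity.** Since $A$ is continuous in the hyperplane, $u$ is symmetric about every hyperplane $\Pi\supset\Sigma$. These reflections generate all the isometries fixing $\Sigma$ pointwise.

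Let $e$ be a unit normal to such a $\Pi$. Suppose $\partial_eu(x)>0$ at a point $x$ on the side to which $e$ points. For all directions near $e$, every point near $x$ is then the lower endpoint of a chord whose length and midpoint height are bounded below. These chords have measure bounded below. They are transverse to $\Sigma_\infty$, so they are counted in $a(R,\cdot)$ once $R$ is far along a good sequence. This contradicts $b(R,\Sigma_i(R))\to0$.

Hence $-\partial_eu\ge0$ on that side. There it is superharmonic, and by the form of the blow-downs it is not identically zero. So it is positive.

**Positive slope of sheets.** Take $\Sigma=\{x_n=0\}$, and put $\theta=\sqrt n\lim Y(R)/R$. Then $u=-\theta|x_n|+o(|x|)$. We claim that
$$v\le C(1+|x|)^{1/2}\quad\text{on }\Sigma.\tag{7.2}$$
If $\theta=0$, the Phragmén–Lindelöf principle in each half-space would extend (7.2) to $\mathbb R^n$. That contradicts $Y(R)=R^{1+o(1)}$. So it suffices to prove (7.2).

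Suppose $x_j\in\Sigma$, $R_j=|x_j|\to\infty$ and $v(x_j)\ge R_j^{1/2}$. Let $Y_j$ denote $Y$ with centre $x_j$. For every centre, $\mathcal N\le1$. On $1\le r\le R_j$, the last two terms of (3.2) have integral at most $C\log R_j/v(x_j)\to0$. Therefore
$$Y_j(r')/r'\le2Y_j(r)/r\qquad(1\le r\le r'\le R_j).\tag{7.3}$$

Let $r_j\le R_j$ be the largest radius at which
$$\sup_{x\in B_1}\Big|\frac{v(x_j+r_jx)}{Y_j(r_j)}-\sqrt n\,|x_n|\Big|=\frac1{10}.$$
By Theorem 3, this radius exists and $r_j\ge cR_j^{1/2}$. Convergence of the blow-downs gives $r_j/R_j\to0$. By (7.3), $Y_j(r_j)\ge r_j^{1-o(1)}$.

Now (7.3) and Lemmas 3.2 and 3.1 show that these rescalings converge to a multiple $V$ of the distance to a hyperplane. The function $V$ is even in $x_n$ and has quadratic mean one on $\partial B_1$. So either $V=\sqrt n\,|x_n|$, or $V$ is independent of $x_n$. Both contradict the choice of $r_j$.

This proves (7.2). Hence $\theta>0$, and $R^{1-n}\int_{B_R}e^{2u}$ converges to $2\theta$ times the volume of the unit ball of $\mathbb R^{n-1}$. ∎

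## References

[AA] W. Allard, F. Almgren, *The structure of stationary one dimensional varifolds with positive density*, Invent. Math. 34 (1976).

[B] F. Brock, *Continuous rearrangement and symmetry of solutions of elliptic problems*, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).

[BC] S. Brendle, K. Choi, *Uniqueness of convex ancient solutions to mean curvature flow in $\mathbb R^3$*, Invent. Math. 217 (2019).

[BCN] H. Berestycki, L. Caffarelli, L. Nirenberg, *Uniform estimates for regularization of free boundary problems*, in Analysis and Partial Differential Equations, Dekker, 1990.

[BV] M.-F. Bidaut-Véron, L. Véron, *Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations*, Invent. Math. 106 (1991).

[CHVY] J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, *Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics*, Invent. Math. 218 (2019).

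[CL] W. Chen, C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991).

[CLZ] X. Cai, M. Lai, C. Zhang, *An area growth estimate of the Liouville equation*, arXiv preprint, 2024.

[D] F. Da Lio, *Partial regularity for stationary solutions to Liouville-type equation in dimension 3*, arXiv:0802.1597.

[DF] E. N. Dancer, A. Farina, *On the classification of solutions of $-\Delta u=e^u$ on $\mathbb R^N$: stability outside a compact set and applications*, Proc. Amer. Math. Soc. 137 (2009).

[DH] F. Da Lio, A. Hyder, *Blow-up analysis of stationary solutions to a Liouville-type equation in 3-D*, arXiv:2303.04464.

[EGLX] A. Eremenko, C. Gui, Q. Li, L. Xu, *Rigidity results on Liouville equation*, arXiv:2207.05587.

[FWWW] H. Fu, K. Wang, W. Wang, K. Wu, *Small-energy regularity for stationary weak solutions of the Liouville equation*, arXiv:2609.26026.

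[GHPY] Y. Guo, Y. Hu, S. Peng, T. Yuan, *Classification of positive solutions to the critical Lane-Emden system*, arXiv:2610.27875.

[GLWX] C. Gui, Q. Li, C. Wang, L. Xu, *Concave entire solutions of the Liouville equation*, arXiv:2610.33571.

[NTTV] B. Noris, H. Tavares, S. Terracini, G. Verzini, *Uniform Hölder bounds for nonlinear Schrödinger systems with strong competition*, Comm. Pure Appl. Math. 63 (2010).
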